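\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\inter}{\operatorname{int}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The structure of negatively curved sheets of finite bending\\ in non-Euclidean elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The plate limit of non-Euclidean elasticity is a variational problem over the $W^{2,2}$ isometric immersions of a Riemannian surface into $\R^3$. Such immersions are developable when the surface is flat, and smooth when its curvature is positive. We determine their local structure for every smooth metric of negative curvature. Although the asymptotic directions are only measurable, they are always tangent to a Lipschitz coordinate net. This net solves a semilinear wave equation, and its singularities are isolated branch points with finitely many rays. We deduce that the immersions are locally of class $C^{1,1/3}$, that this exponent is optimal, and that branch points are the only local obstruction to approximation by smooth isometric immersions. In constant curvature, we extend Hilbert's theorem to finite-bending immersions with finitely many branch points, and show that no triply periodic pseudospherical surface has locally finite bending.
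\end{abstract}

\noindent\textbf{Keywords:} Incompatible elasticity $\cdot$ Plates $\cdot$ Sobolev isometric immersions $\cdot$ Negative curvature $\cdot$ Asymptotic curves

\section{Introduction}

Leaves, petals and responsive gels acquire their shape by growing or swelling non-uniformly \cite{KES07}. When the margin of a sheet grows more than its interior, the intrinsic geometry becomes negatively curved and the sheet ruffles. Non-Euclidean elasticity \cite{ESK09} describes such a sheet as a neighborhood of thickness $h$ of a Riemannian surface $(\S,\g)$, with an energy that penalizes changes of length.

Two reduced models govern the limit $h\to0$. Kupferman and Maor \cite{KM14} extended the membrane limit of Le Dret and Raoult \cite{LR95} to this setting. A frame-indifferent membrane energy sees only stretching, so it cannot distinguish between isometric immersions of $\S$. The choice between them is made at order $h^2$. There, by the work of Lewicka and Pakzad \cite{LP11} and of Kupferman and Solomon \cite{KS14}, which builds on \cite{FJM02}, the limit is a bending energy that is finite precisely on the $W^{2,2}$ isometric immersions $\S\to\R^3$. To learn which shapes this theory permits, one has to know what these immersions look like.

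The answer depends on the sign of the Gaussian curvature $K$. If $K=0$, they are developable, locally $C^{1,1/2}$, and approximable by smooth isometric immersions; see Kirchheim \cite{Kir03}, Pakzad \cite{Pak04}, M\"uller and Pakzad \cite{MP05} and Hornung \cite{Hor11}. If $K>0$, they are smooth, as shown by Hornung and Vel\v ci\'c \cite{HV18}.

Much less is known when $K<0$. A smooth negatively curved surface is organized by its two families of asymptotic curves, the characteristics of the Gauss--Codazzi system. Hartman and Wintner \cite{HW51} constructed asymptotic coordinates on $C^2$ surfaces of constant curvature; see also \cite{DS16}. Below $C^2$ there can be \emph{branch points}, at which more than four asymptotic rays meet. These were studied by Rozendorn \cite{Roz66}. Gemmer, Shearman and Venkataramani \cite{GV11,SV21} assembled branched pseudospherical surfaces from regular pieces and gave evidence that branching lowers the energy. It was shown in \cite{SV21} that branch points of such surfaces obstruct smooth approximation. Recently, Derfner, Kupferman and Maor \cite{DKM26} constructed branched immersions near any point of a negatively curved surface, and deduced that $C^2$ isometric immersions are in general not dense among $W^{2,2}$ ones. Weak solutions have also been constructed by methods of conservation laws \cite{CSW10,Li26}.

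For an \emph{arbitrary} $W^{2,2}$ isometric immersion with $K<0$, the theory of mappings of finite distortion shows that the Gauss map is continuous and is locally a branched covering \cite{GHP19,IS93}. The asymptotic directions, however, are merely measurable line fields, and the angle between them need not be bounded below. We know of no earlier result showing that they are tangent to a net of curves. The closest one is Kirchheim's analysis \cite{Kir03} of $W^{2,\infty}$ solutions of the model equation $\det\nabla^2z=-1$, where the maps $\nabla^\perp z\pm\mathrm{id}$ have rank one and serve as explicit first integrals.

In this paper we prove that such a net always exists, for every smooth metric with $K<0$ and with no assumption beyond finite bending. Near each point, the immersion is described by finitely many Lipschitz solutions $X(u,v)\in\S$ of
\[
\nabla_v(kX_u)+\nabla_u(kX_v)=0,\qquad k=\sqrt{-K}.
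\]
This is the counterpart of developability for negative curvature. From it we obtain the optimal regularity $C^{1,1/3}$, a local converse of the non-density results of \cite{SV21,DKM26}, and two extensions of Hilbert's theorem \cite{Hil01}.

The main new observation is a Poincar\'e inequality that involves the derivative in only one asymptotic direction. By duality it produces bounded integrating factors, and thus first integrals that replace the explicit ones of the model equation. We study their level curves using a theorem of Ntalampekos \cite{Nta20}, and a disintegration along level sets of the kind used by Alberti, Bianchini and Crippa \cite{ABC14}. We then embed the surface locally in a product of two trees. Trees are a familiar tool for measured laminations \cite{MS91} and for maps of rank one \cite{WY14}; here the work lies in showing that the trees are finite and that the map is injective.

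\section{Problem statement and main results}

\subsection{Configurations of finite bending}

Let $(\S,\g)$ be a smooth oriented surface without boundary, with curvature $K=-k^2$, $k>0$. We denote by $dA$ its area form, by $\nabla$ its Levi-Civita connection and by $J$ the rotation by $\pi/2$. A \emph{finite-bending immersion} is a map $f\in W^{2,2}_\loc(\S;\R^3)$ that pulls back the Euclidean metric to $\g$ almost everywhere.

Given a positive orthonormal frame $E_1,E_2$, define the Gauss map $N$, the frame $R\in W^{1,2}_\loc$ and the symmetric shape operator $B\in L^2_\loc$ by
\[
N=df(E_1)\times df(E_2),\qquad R=(df(E_1),df(E_2),N)\in SO(3),\qquad dN=-df\circ B .
\]
The Gauss--Weingarten equations
\begin{equation}\label{eq:GW}
dR=R\,\Omega_B
\end{equation}
hold a.e., where $\Omega_B(Z)\in\mathfrak{so}(3)$ is linear in the pair $(Z,BZ)$ and has smooth coefficients. Their integrability condition is valid for $R\in W^{1,2}\cap L^\infty$, and gives $\det B=K$ a.e. A $W^{1,2}_\loc$ map from a surface to the sphere with a.e.\ negative Jacobian is continuous \cite{GHP19}. Hence $N$ is continuous.

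\subsection{Asymptotic curves and nets}

The operator $JB$ is traceless and has eigenvalues $\pm k$. Its eigenlines are the \emph{asymptotic directions}. Since $N\times dN=-df\circ JB$, the following definition extends the classical one, and is meaningful for every Lipschitz curve.

\begin{definition}
A Lipschitz curve $\gamma$ is \textbf{$\pm$-asymptotic} if $N\circ\gamma$ is Lipschitz and
\[
k\,(f\circ\gamma)'\pm N\times(N\circ\gamma)'=0\qquad\text{a.e.}
\]
\end{definition}

For $m\ge2$ and $\rho>0$, let $\Sigma_m$ be the topological disc made of $2m$ copies of the square $\{0\le u,v\le\rho\}$, glued cyclically around the origin, alternately along the edges $\{u=0\}$ and $\{v=0\}$. By changing signs of coordinates we identify $\Sigma_2$ with $[-\rho,\rho]^2$.

\begin{definition}\label{df:net}
A \textbf{net} of order $m$ at $p\in\S$ is a Lipschitz homeomorphism $X$ of $\Sigma_m$ onto a closed neighborhood of $p$, with $X(0)=p$, such that on each square:
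\begin{enumerate}
\item $|X_u|$ and $|X_v|$ are essentially bounded away from zero, the Jacobian $\Lambda=|dA(X_u,X_v)|$ is positive a.e., and $1/\Lambda\in L^1$;
\item in the sense of distributions,
\begin{equation}\label{eq:wave}
2k\,\nabla_vX_u+k_vX_u+k_uX_v=0 ,
\end{equation}
where $k$ stands for $k\circ X$.
\end{enumerate}
The images of the $2m$ glued edges are its \textbf{rays}. It is an \textbf{asymptotic net of $f$} if every curve $X(\cdot,v)$ is $+$-asymptotic and every curve $X(u,\cdot)$ is $-$-asymptotic.
\end{definition}

A net and its inverse preserve null sets and are differentiable a.e. By the chain rule, an asymptotic net therefore determines the shape operator through
\begin{equation}\label{eq:B}
JB\,X_u=kX_u,\qquad JB\,X_v=-kX_v\qquad\text{a.e.}
\end{equation}
In particular $|B|\circ X$ is comparable to $1/\Lambda$, and $\int|B|^2\,dA$ is comparable to $\iint du\,dv/\Lambda$.

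\subsection{Main results}

\begin{theorem}[Structure]\label{tm:main}
Let $f$ be a finite-bending immersion of $(\S,\g)$. Then $f\in C^1$, and $f$ has an asymptotic net at every point $p$. Its order $m=m(p)$ is determined by $f$: the local degree of $N$ at $p$ is $1-m$. The points with $m\ge3$ form a closed discrete set, and they are exactly the points at which $N$ is not locally injective.
\end{theorem}

We call the points with $m\ge3$ \emph{branch points}.

\begin{theorem}[Approximation]\label{tm:approx}
Let $f$ be a finite-bending immersion and let $p\in\S$.
\begin{enumerate}
\item On some neighborhood of $p$, $f$ is a strong $W^{2,2}$ limit of $C^{1,1}$ isometric immersions, each of which is smooth on $2m(p)$ sectors with vertex $p$.
\item If $p$ is not a branch point, these immersions can be chosen smooth.
\item If $p$ is a branch point, then on no neighborhood of $p$ is $f$ even a weak $W^{2,2}$ limit of $C^2$ isometric immersions.
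\end{enumerate}
\end{theorem}

Part 3 is a form of the obstruction found in \cite{SV21,DKM26}, and we include its short proof for completeness.

\begin{theorem}[Regularity]\label{tm:reg}
Every finite-bending immersion belongs to $C^{1,1/3}_\loc$. For every $(\S,\g)$ as above and every $p\in\S$, some neighborhood of $p$ has a finite-bending immersion that is not $C^{1,\sigma}$ near $p$ for any $\sigma>1/3$.
\end{theorem}

\begin{theorem}[Hilbert's theorem for finite bending]\label{tm:hilbert}
The hyperbolic plane $\HH^2$ has no finite-bending immersion with either of the following properties:
\begin{enumerate}
\item it has finitely many branch points;
\item its shape operator descends to a closed oriented quotient surface of $\HH^2$.
\end{enumerate}
\end{theorem}

Part 2, applied to a finite cover, shows that no closed surface of curvature $-1$ has a $W^{2,2}$ isometric immersion into a complete flat $3$-manifold. In particular, there are no triply periodic pseudospherical surfaces of locally finite bending, with or without branch points.

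\section{Preliminaries}

We fix $p\in\S$, and denote by $D_r$ the open geodesic disc of radius $r$ about $p$. Positive constants $c,C$ may depend on $\g$, $f$ and $p$, but not on the parameters that are chosen small. We write $a\asymp b$ if $ca\le b\le Ca$.

\subsection{Two forms of rank one}

After a rigid motion, $f(p)=0$ and $N(p)=e_3$. We take $r$ so small that $N_3\ge1/2$ on $D_r$. The map $x=(f_1,f_2)$ then has Jacobian $N_3$, and $dx$ has singular values $1$ and $N_3$. The $\R^3$-valued $L^2$ forms
\[
\Xi_\pm=k\,df\pm N\times dN=df\circ(k\mp JB)
\]
have rank one a.e., and their kernels are the asymptotic directions. By the Gauss equation, their distributional exterior derivatives
\[
d\Xi_\pm=dk\wedge df\pm2KN\,dA
\]
are bounded. Let $\xi_\pm=dx\circ(k\mp JB)$ consist of the first two components of $\Xi_\pm$.

For $a,b\in\R^2$ write $a\times b=a_1b_2-a_2b_1$, and similarly $dx\times\xi=dx_1\wedge\xi_2-dx_2\wedge\xi_1$. Since $k\mp JB$ has trace $2k$,
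\begin{equation}\label{eq:xi}
\xi_++\xi_-=2k\,dx,\qquad |d\xi_\pm|\le C,\qquad dx\times\xi_\pm=2kN_3\,dA .
\end{equation}
Consequently, if $r$ is small and $|x_0|\le r$, then on $D_r$
\begin{equation}\label{eq:positive}
d\big((x-x_0)\times\xi_\pm\big)=dx\times\xi_\pm+(x-x_0)\times d\xi_\pm\ge c\,dA .
\end{equation}

\subsection{Level sets and trees}

A continuous function on a planar domain is \emph{monotone} if, on the closure of each relatively compact open subset, it attains its maximum and its minimum on the boundary. We use the following known results.
\begin{itemize}
\item[(F1)] If $w\in W^{1,2}_\loc$ is continuous and $G\ge0$ is Borel, then $\int G\,|dw|\,dA=\int_\R\int_{\{w=t\}}G\,d\mathcal H^1\,dt$ \cite{MSZ03}.
\item[(F2)] If $w$ is also monotone, then a.e.\ level set of $w$ is an embedded one-dimensional topological submanifold of locally finite length \cite{Nta20}.
\item[(F3)] If $w$ is absolutely continuous on a compact interval, then $\int|w'|=\int\#w^{-1}(t)\,dt$. For a.e.\ $t$, the set $w^{-1}(t)$ is finite and $w-t$ changes sign at each of its points.
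\item[(F4)] A planar homeomorphism of class $W^{1,2}_\loc$ maps null sets to null sets \cite[Chapter 4]{HK14}.
\item[(F5)] A connected metric space is an $\R$-tree if, for any four points, the two largest of the sums $d_{12}+d_{34}$, $d_{13}+d_{24}$, $d_{14}+d_{23}$ are equal \cite[Chapter 3]{Eva08}.
\end{itemize}

\subsection{The Goursat problem}

In isothermal coordinates centered at $p$, equation \eqref{eq:wave} reads
\begin{equation}\label{eq:chart}
X_{uv}=\Gamma(X)(X_u,X_v),
\end{equation}
where $\Gamma$ is a smooth field of symmetric bilinear maps. A Lipschitz solution has $X_{uv}\in L^\infty$, so $v\mapsto X_u(\cdot,v)$ and $u\mapsto X_v(u,\cdot)$ are Lipschitz with values in $L^\infty$. The next lemma is proved in Appendix~\ref{ap:goursat}.

\begin{lemma}\label{lm:goursat}
Given $M$, let $\rho$ be small enough and let $I=[0,\rho]$ or $[-\rho,\rho]$. Let $\gamma,\tilde\gamma:I\to\R^2$ be $M$-Lipschitz curves that vanish at $0$. Then \eqref{eq:chart} has a unique solution on $I^2$ with $X(\cdot,0)=\gamma$, $X(0,\cdot)=\tilde\gamma$ and $|X_u|,|X_v|\le2M$. Moreover:
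\begin{enumerate}
\item $X$ is $C^1$, respectively smooth, if the data are.
\item $X$ is a Lipschitz function of the data in $W^{1,\infty}$, uniformly in $\rho$.
\item If $X_u\times X_v\ge\e>0$ a.e., then the solutions $X^\delta$ obtained by mollifying $\gamma'$ and $\tilde\gamma'$ converge to $X$ on $(I/2)^2$, uniformly and in $W^{1,1}$. For small $\delta$ they satisfy $X^\delta_u\times X^\delta_v\ge\e/2$ there.
\end{enumerate}
\end{lemma}

Let $X$ be a Lipschitz solution with $|X_u|,|X_v|\ge c$, and let $\phi$ be the signed angle from $X_u$ to $X_v$. For $Q=[u_1,u_2]\times[v_1,v_2]$ set
\[
\Delta_Q\phi=\phi(u_2,v_2)-\phi(u_1,v_2)-\phi(u_2,v_1)+\phi(u_1,v_1).
\]
By \eqref{eq:wave}, as $v$ varies, $X_u$ rotates relative to a parallel field at a rate $O(|dk|\,|\sin\phi|)$. The same holds for $X_v$ as $u$ varies. Comparing with the holonomy around $X(\partial Q)$ gives a version of the formula of Hazzidakis: for a.e.\ $Q$,
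\begin{equation}\label{eq:hazz}
\Delta_Q\phi\equiv\int_QX^\star(k^2\,dA)+O\Big(\sup|dk|\int_{\partial Q}|\sin\phi|\Big)\pmod{2\pi}.
\end{equation}

\section{Proof of the main results}

\subsection{The structure theorem}

We divide the proof of Theorem~\ref{tm:main} into six steps. The first three produce two families of asymptotic curves, the next two assemble them into a net, and the last computes the degree.

\paragraph{Step 1: First integrals}
Let $\xi$ be either of the forms $\xi_\pm$.

\begin{lemma}\label{lm:poincare}
For small $r$ and every $\vp\in W^{1,2}_0(D_r)$,
\[
\int|\vp|\,dA\le Cr\int|d\vp\wedge\xi| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:positive},
$c\int|\vp|\,dA\le\int|\vp|\,d(x\times\xi)=-\int d|\vp|\wedge(x\times\xi)$, and $|x|\le r$.
\end{proof}

\begin{proposition}\label{pr:integrals}
For small $r$ there are continuous monotone functions $w^1,w^2\in W^{1,2}(D_r)$ such that, at a.e.\ point, $dw^1\ne0$, $dw^2\neq 0$, and
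\begin{equation}\label{eq:comparable}
|dw^1(Z)|+|dw^2(Z)|\asymp|\xi(Z)|\qquad\text{for all tangent vectors }Z .
\end{equation}
In particular $\ker dw^1=\ker dw^2=\ker\xi$ a.e.
\end{proposition}

\begin{proof}
Consider the subspace $\{d\vp\wedge\xi:\vp\in C_c^\infty(D_r)\}$ of $L^1(D_r;\R^2)$. By Lemma~\ref{lm:poincare} and \eqref{eq:xi}, the functional $d\vp\wedge\xi\mapsto\int\vp\,d\xi_i$ is well defined on it and has norm at most $Cr$. The Hahn--Banach theorem gives $a_i\in L^\infty(D_r;\R^2)$, with $|a_i|\le Cr$, such that
\[
\int d\vp\wedge(a_i\cdot\xi)=\int\vp\,d\xi_i=-\int d\vp\wedge\xi_i .
\]
Thus $\xi_i+a_i\cdot\xi$ is closed, and equals $dw^i$ for some $w^i\in W^{1,2}(D_r)$. For small $r$ this gives \eqref{eq:comparable}.

The map $W=(w^1,w^2)$ has rank one a.e. The sets $\{e\cdot dW=0\}$ are therefore essentially disjoint for non-parallel unit vectors $e$, and all but countably many are null. After composing $W$ with a rotation, both $dw^1$ and $dw^2$ are nonzero a.e.

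Let $w=w^i$. Since $\xi$ has rank one, $dw\wedge\xi=0$. If $(w-t)_+\in W^{1,2}_0(U)$ for some open $U\subset D_r$, then Lemma~\ref{lm:poincare} shows that $w\le t$ in $U$. The same holds for $-w$. Hence, for a.e.\ circle about any point, the essential oscillation of $w$ inside the circle is bounded by its oscillation on the circle. By the Courant--Lebesgue lemma $w$ is continuous, and the same maximum principle shows that it is monotone.
\end{proof}

We now fix $r$, and denote by $w^i_\pm$ the functions associated with $\xi_\pm$.

\paragraph{Step 2: Leaves}
We first select curves along which calculus is valid, by Fuglede's method. Fix Borel representatives, and mollify $f$, $R$, $w^i_\pm$ and $\xi_\pm$ in a chart. Choose a sequence of scales along which the $L^2_\loc$ errors of these objects, and of $df$, $dR$ and $dw^i_\pm$, are summable. Let $G\in L^2_\loc(D_r)$ be the sum of all the pointwise errors and of $1+|dR|$. Set $G=\infty$ on a Borel null set outside of which the preceding a.e.\ statements hold.

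A rectifiable curve is \emph{regular} if $\int_\gamma G\,ds<\infty$. Passing to the limit in the mollifications, we see that $f$, $R$ and $w^i_\pm$ are absolutely continuous and obey the chain rule along regular curves. Here $R$ is understood as the pointwise limit of its mollifications. Likewise, Stokes' theorem holds for $\xi_\pm$ and $(x-x_0)\times\xi_\pm$ on Jordan domains with regular boundary.

Almost every circle about $p$ is regular. Fix a closed disc $D\subset D_r$ about $p$ with regular boundary, and let $D'$ be the concentric closed disc of half the radius.

Let $w=w^i_\pm$. By (F1) and (F2), for a.e.\ $t$ the set $\{w=t\}$ is a one-dimensional manifold whose compact subarcs are regular; this uses $G|dw|\in L^1_\loc$. It contains no closed curve, since $w$ is monotone and $dw\ne0$ a.e. The function $w-t$ has locally constant sign on each side of a level curve, so a curve along which it changes sign at an isolated zero crosses the level curve. By (F3) applied to $\partial D$, for a.e.\ $t$ the set $D\cap\{w=t\}$ is therefore a finite disjoint union of arcs, each meeting $\partial D$ exactly at its two endpoints.

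We call these arcs \emph{$\pm$-leaves}, and discard further null sets of levels when needed. A leaf $L$ divides $D\setminus L$ into two \emph{sides}; it \emph{separates} two points if they lie in different sides. The tangent of a $\pm$-leaf lies a.e.\ in $\ker\xi_\pm$. Both $w^1_\pm$ and $w^2_\pm$ are thus constant on it, so two leaves of the same sign are equal or disjoint. By (F1), the leaves of either sign cover almost all of $D$.

\begin{lemma}\label{lm:transversal}
For a.e.\ level, each leaf has an arclength parametrization $\gamma$ and an absolutely continuous unit vector field $Y(s)\in\R^2$ such that, with $x'=(x\circ\gamma)'$,
\[
Y\times x'>0\qquad\text{and}\qquad|Y'|\le C\,Y\times x'\qquad\text{a.e.}
\]
\end{lemma}

\begin{proof}
Let $\tau=J\nabla w/|\nabla w|$. Suppose that $a\,dw\in L^2$ and $d(a\,dw)=\sigma\,dA$ with $\sigma\in L^\infty$. Test this equation with $\vp\,\psi(w)$, where $\vp\in C_c^\infty(\inter D)$ and $\psi\in C_c^\infty(\R)$. The term with $\psi'$ vanishes. Using (F1) and a countable dense set of functions $\vp$, we find that for a.e.\ $t$ and all $\vp$,
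\begin{equation}\label{eq:slice}
\int_{\{w=t\}}a\,d\vp(\tau)\,ds=\int_{\{w=t\}}\frac{\sigma}{|dw|}\,\vp\,ds .
\end{equation}
A cutoff shows that this holds on each leaf separately.

We note that if $b\in L^1$ and $\int b\,(\vp\circ\gamma)'\,ds=0$ for all $\vp$, then $b$ is constant. Indeed, the vector measure $b\gamma'ds$ is then divergence free in $\inter D$. It is thus the rotated gradient of a function that is constant on each side of the leaf, and Green's theorem identifies $b$ with the jump.

Since $\tau=\pm\gamma'$ a.e., the case $a=1$, $\sigma=0$ shows that we can orient the leaf so that $\gamma'=\tau$. In general, adding to $a$ a primitive of $\sigma/|dw|$, we conclude from \eqref{eq:slice} that $a$ is absolutely continuous along the leaf, with $a'=-\sigma/|dw|$.

Now write $\xi=V\,dw$, where $V\in\R^2$ and $|V|\ge c$ by \eqref{eq:comparable}. Applying the above to the components of $V$ gives $|V'|\le C/|dw|$. The last identity in \eqref{eq:xi} reads $V\times x'=2kN_3/|dw|$. Hence $Y=V/|V|$ has the required properties.
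\end{proof}

\paragraph{Step 3: Leaves of opposite signs meet at most once}

\begin{proposition}\label{pr:bigon}
A $+$-leaf and a $-$-leaf have at most one common point.
\end{proposition}

\begin{proof}
Suppose that a $+$-leaf $L$ and a $-$-leaf $L'$ have two common points. They share no subarc, since $\ker\xi_+\cap\ker\xi_-=0$ wherever $G<\infty$. Hence a subarc $\gamma$ of $L$ and a subarc of $L'$ bound a Jordan domain $U$.

By changing $L'$, we may assume that the length $\ell$ of $\gamma$ is as small as we wish. Indeed, $w^1_-$ is constant on no subarc of $\gamma$. By (F3), some $-$-leaf other than $L'$ crosses $\gamma$ in its middle third. It enters $U$ and cannot meet $L'$, so it returns to $\gamma$. This gives a new domain of the same kind, whose side on $L$ has length at most $2\ell/3$, and we can iterate.

Let $Y$ be given by Lemma~\ref{lm:transversal}, let $x_0,Y_0$ be the values of $x,Y$ at the start of $\gamma$, and set
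\[
\eta=\int_\gamma Y\times x'\,ds>0 .
\]
Then $|Y-Y_0|\le C\eta$ on $\gamma$. For small $\ell$ it follows that
\begin{equation}\label{eq:eta}
\int_\gamma k\,Y_0\times x'\,ds\ge c\eta,\qquad\int_\gamma|Y_0\times x'|\,ds\le C\eta .
\end{equation}
The form $\xi_-$ vanishes along $L'$ and equals $2k\,dx$ along $\gamma$. Stokes' theorem, together with \eqref{eq:xi} and \eqref{eq:positive}, gives
\[
\Big|\int_\gamma k\,x'\,ds\Big|\le C|U|,\qquad c|U|\le\Big|\int_\gamma k\,(x-x_0)\times x'\,ds\Big| .
\]
By \eqref{eq:eta}, the first inequality implies $\eta\le C|U|$. The components of $x'$ parallel and orthogonal to $Y_0$ have $L^1$ norms at most $\ell$ and $C\eta$, so the second implies $|U|\le C\ell\eta$. Thus $\eta\le C\ell\eta$, which is false for small $\ell$.
\end{proof}

\paragraph{Step 4: An embedding into a product of finite trees}
Let $\mu_\pm$ be the measure on $\pm$-leaves obtained by counting leaves in $\{w^i_\pm=t\}$, integrating over $t$, and summing over $i$. It has no atoms. It is finite by (F3), since every leaf ends on $\partial D$. For $q,q'\in D$ define
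\[
d_\pm(q,q')=\mu_\pm\{L:\ L\text{ separates }q\text{ from }q'\};
\]
see Appendix~\ref{ap:meas} for measurability. These are pseudometrics, and they are continuous on $D\times D$ by dominated convergence.

If a regular curve $\gamma$ in $D$ joins $q$ to $q'$, then (F3) gives
\begin{equation}\label{eq:crofton}
d_\pm(q,q')\le\int_\gamma|dw^1_\pm|+|dw^2_\pm| ,
\end{equation}
with equality if $\gamma$ is simple and meets every $\pm$-leaf at most once. Proposition~\ref{pr:bigon} and \eqref{eq:comparable} therefore show that for $q,q'$ on a $\pm$-leaf,
\begin{equation}\label{eq:length}
d_\pm(q,q')=0,\qquad d_\mp(q,q')\asymp\text{length of the leaf between $q$ and $q'$}.
\end{equation}

We use an elementary fact about two leaves of the same sign: among the four intersections of a side of one with a side of the other, at least one is empty.

\begin{lemma}\label{lm:count}
There is $n_0$ such that, if $L_1,\dots,L_n$ are leaves of the same sign that meet $D'$ and have pairwise disjoint sides $H_1,\dots,H_n$, then $n\le n_0$.
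\end{lemma}

\begin{proof}
The length of $L_j$ is at least the radius of $D$. Its endpoints are joined by the arc $\overline{H_j}\cap\partial D$, and these arcs have disjoint interiors. By \eqref{eq:length} and \eqref{eq:crofton}, each of them carries a fixed positive amount of the finite measure $|dw^1_\mp|+|dw^2_\mp|$ on $\partial D$.
\end{proof}

Let $\pi_\pm:D'\to\T_\pm$ be the quotient of $D'$ by the relation $d_\pm=0$.

\begin{proposition}\label{pr:trees}
The metric spaces $\T_\pm$ are finite trees.
\end{proposition}

\begin{proof}
Given four points, leaves of one sign can induce at most one of the three partitions into two pairs. A leaf that induces this partition contributes $0,2,2$ to the sums in (F5). Almost every other leaf contributes equally to all three. Hence $\T_\pm$ is a compact $\R$-tree. Such a tree is the convex hull of its endpoints, so it suffices to bound their number.

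Let $q_1,\dots,q_n\in D'$, $n\ge3$, project to distinct endpoints. In the finite tree that these span, choose an interior point of the edge ending at $\pi_\pm(q_j)$, and a preimage $q_j'$ of it. For $l\ne j$,
\[
d_\pm(q_j,q_l)=d_\pm(q_j,q_j')+d_\pm(q_j',q_l).
\]
Thus a.e.\ leaf that separates $q_j$ from $q_j'$ also separates $q_j$ from every other $q_l$. Choose one such leaf, and let $H_j$ be its side containing $q_j$. For two of the chosen leaves, three of the four intersections of sides contain one of the points $q_1,\dots,q_n$, so the fourth, $H_j\cap H_l$, is empty. All these leaves meet $D'$, and Lemma~\ref{lm:count} gives $n\le n_0$.
\end{proof}

\begin{proposition}\label{pr:injective}
Let $d=d_++d_-$. If $q\in\inter D'$, $q'\in D$ and $q\ne q'$, then $d(q,q')>0$.
\end{proposition}

\begin{proof}
Suppose that $d(q,q')=0$. We first find a continuum containing $q$ and $q'$ on which $d$ vanishes. Almost every leaf has $q$ and $q'$ in the same side. Being separated by a given leaf is an open condition on pairs of points. By Lindel\"of's theorem there is a sequence $L_n$ of leaves, each having $q$ and $q'$ in the same side, such that every pair with $d>0$ is separated by some $L_n$.

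Let $\Pi_n$ be the intersection of the closures of the sides of $L_1,\dots,L_n$ that contain $q$, with $\Pi_0=D$. By Proposition~\ref{pr:bigon}, each of these closed sides meets the arc $L_{n+1}$ in a connected, possibly empty, set. Hence so does $\Pi_n$. Now $L_{n+1}$ divides $\Pi_n$ into two closed sets with intersection $\Pi_n\cap L_{n+1}$, one of which is $\Pi_{n+1}$. If two closed sets have connected union and connected intersection, each is connected. By induction, every $\Pi_n$ is connected. Thus $E=\bigcap\Pi_n$ is a continuum containing $q$ and $q'$, and $d=0$ on $E\times E$.

Choose distinct points $z_0,\dots,z_{n_0}\in E\cap\inter D'$, and let $\delta$ be small. Almost every $+$-leaf has all of them in one side. Since $w^1_+$ is constant on no disc, there is such a leaf $M_j$ meeting the $\delta$-disc about $z_j$. Let $H_j$ be its other side.

By Lemma~\ref{lm:count}, two of the sets $H_j$ intersect. The opposite sides intersect too, so the two sets are nested, say $H_j\subset\overline{H_l}$ with $j\ne l$. The $\delta$-disc about $z_j$ contains a point of $M_j\subset\overline{H_l}$ and the point $z_j\notin\overline{H_l}$, so it meets $M_l$. Thus $M_l$ passes within $\delta$ of both $z_j$ and $z_l$. Let $\delta\to0$ along a sequence for which $j$ and $l$ are fixed. By \eqref{eq:length} and the continuity of $d$, the Riemannian distance between $z_j$ and $z_l$ is at most $Cd(z_j,z_l)=0$, a contradiction.
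\end{proof}

\paragraph{Step 5: Construction of the net}

\begin{proposition}\label{pr:net}
The map $f$ is $C^1$ near $p$ and has an asymptotic net $X$ at $p$, for which $R\circ X$ is Lipschitz.
\end{proposition}

\begin{proof}
Let $\Phi=(\pi_-,\pi_+):D'\to\T_-\times\T_+$. For small $\rho$, the open $\rho$-balls about $\pi_\mp(p)$ are stars with finitely many legs, and their product $P$ does not meet $\Phi(\partial D')$. The set $P$ is a union of squares, one for each pair of legs; it is the cone over a complete bipartite graph. By Proposition~\ref{pr:injective}, $\Phi$ maps the open set $U=\Phi^{-1}(P)$ homeomorphically onto a closed subset of $P$.

By invariance of domain, $\Phi(U)$ either contains or misses each open square, and the preimage of the edges has empty interior. Hence $\Phi(U)$ is the cone over a subgraph. As this cone is a surface, the subgraph is a cycle. A cycle in a simple bipartite graph has length $2m\ge4$. Decreasing $\rho$, we obtain a homeomorphism $X=\Phi^{-1}$ of $\Sigma_m$ onto a closed neighborhood of $p$, with coordinates
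\[
u=d_-(p,\cdot),\qquad v=d_+(p,\cdot).
\]

\emph{Lipschitz bounds.} By \eqref{eq:length}, on a $+$-leaf $\pi_+$ is constant and $\pi_-$ is injective. Leaves do not end in $U$. So a $+$-leaf that meets the image of an open square contains a whole line $X(\cdot,v)$ of that square, and continues into the adjacent one. Along it $|X_u|\asymp1$. Since $BX_u=-kJX_u$ there, \eqref{eq:GW} gives the first of the equations
\begin{equation}\label{eq:rolling}
(R\circ X)_u=R\,\Omega_{-kJ}(X_u),\qquad(R\circ X)_v=R\,\Omega_{kJ}(X_v),
\end{equation}
whose coefficients are smooth. The second holds in the same way along $-$-leaves.

These horizontal and vertical lines are dense in each square. Therefore $X$ is Lipschitz, and $R\circ X$ extends from their union to a Lipschitz map on $\Sigma_m$. The leaves cover almost all of $D$, so $R$ has a continuous representative and $f\in C^1$ near $p$. Equations \eqref{eq:rolling} pass to limits of lines, since they are linear in the velocity. Thus all the coordinate lines are asymptotic.

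\emph{The wave equation.} With $F=f\circ X$ and $n=N\circ X$, we have $kF_u=-n\times n_u$ and $kF_v=n\times n_v$. The maps $k$, $F$ and $n$ are Lipschitz. Differentiating the first relation in $v$ and the second in $u$, and adding, we get
\begin{equation}\label{eq:extrinsic}
2kF_{uv}+k_vF_u+k_uF_v=2\,n_u\times n_v=-2k^2\,F_u\times F_v
\end{equation}
in distributions. Taking scalar products with the Lipschitz fields $df(E_i)\circ X$, and using \eqref{eq:rolling}, yields \eqref{eq:wave}. In particular $X_u(\cdot,v)\in L^\infty$ depends continuously on $v$, so $|X_u|\ge c$ a.e.\ on every line. Similarly $|X_v|\ge c$.

\emph{The Jacobian.} By \eqref{eq:crofton}, applied to almost all lines in a chart, $u,v\in W^{1,2}$. Hence $X^{-1}$ preserves null sets by (F4). The set $X(\{\Lambda=0\})$ is null by the area formula, so $\Lambda>0$ a.e. Now \eqref{eq:B} holds, and $B\in L^2$ gives $1/\Lambda\in L^1$.
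\end{proof}

The derivation of \eqref{eq:extrinsic} is valid across the edges when adjacent squares are unfolded. In particular, for $m=2$, everything said below about a single square applies to all of $[-\rho,\rho]^2$.

\paragraph{Step 6: Chords and the degree of the Gauss map}
Let $X$ be any asymptotic net of $f$ at $p$, restricted to a small $\rho$, and write $x$ also for $x\circ X$. Consider a square on which $X$ preserves orientation; on the others all cross products change sign. Let $T=x_u/|x_u|$ and $Y=x_v/|x_v|$. By \eqref{eq:extrinsic},
\[
T\times Y\asymp\Lambda,\qquad|T_v|+|Y_u|\le C\Lambda .
\]
For a rectangle $I\times I'$ in the square, set
\[
\Lambda_I(v)=\int_I\Lambda\,du,\qquad\Lambda_{I'}(u)=\int_{I'}\Lambda\,dv,\qquad\A(I\times I')=\int_I\int_{I'}\Lambda .
\]
For every $(u_0,v_0)\in I\times I'$ and a.e.\ $(u,v)\in I\times I'$, we then have
\begin{equation}\label{eq:freeze}
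\big|T(u,v_0)\times Y(u_0,v)-(T\times Y)(u,v)\big|\le C\big(\Lambda_{I'}(u)+\Lambda_I(v)\big).
\end{equation}

\begin{lemma}\label{lm:chords}
Let $\rho$ be small. For $(u_0,v_0)\in I\times I'$ and measurable weights $\chi,\tilde\chi$ with values in $[1/2,2]$,
\[
\Big(\int_I\chi(u)\,x_u(u,v_0)\,du\Big)\times\Big(\int_{I'}\tilde\chi(v)\,x_v(u_0,v)\,dv\Big)\ge c\,\A(I\times I').
\]
\end{lemma}

\begin{proof}
The left-hand side is the integral of $T(u,v_0)\times Y(u_0,v)$ against a weight comparable to $1$. The right-hand side of \eqref{eq:freeze} has integral at most $C\rho\,\A(I\times I')$, and can be absorbed.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{tm:main}]
The map $y=(N_2,-N_1)/N_3$ represents $N$ in an oriented chart of the sphere. The identity $(N/N_3)'=-e_3\times(N\times N')/N_3^2$ shows that $y'=\pm\lambda x'$ along $\pm$-asymptotic curves, where $\lambda=k/N_3^2$. For $\theta\in[0,1]$ let $\chi_\theta=1-\theta+\theta\lambda/\lambda(p)$, and define on each square
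\[
a_\theta(u,v)=\int_0^u(\chi_\theta x_u)(u',0)\,du',\qquad b_\theta(u,v)=\int_0^v(\chi_\theta x_v)(u,v')\,dv' .
\]
These maps are continuous on $\Sigma_m$, and $x=a_0+b_0$, $y=\lambda(p)(a_1-b_1)$. By Lemma~\ref{lm:chords}, $a_\theta\ne0$ if $u>0$, and $b_\theta\ne0$ if $v>0$. If $uv>0$, then $a_\theta\times b_\theta$ is nonzero and has the sign of the orientation of the square. Thus $a_\theta-b_\theta$ vanishes only at the center, and the local degree of $N$ is the winding number of $a_0-b_0$.

View these vectors as complex numbers. The quotient $(a_0-b_0)/(a_0+b_0)$ equals $1$ on the edges $\{v=0\}$ and $-1$ on the edges $\{u=0\}$. In between, its imaginary part has the sign of $-a_0\times b_0$. As we circle $p$ counterclockwise, its argument therefore changes by $-\pi$ in each square. Since $x$ has winding number $1$, the local degree is $1-m$.

Every other point in the interior of the net has an asymptotic net of order $2$, obtained by restriction. Hence the points with $m\ge3$ do not accumulate. At such a point the degree is at most $-2$, so $N$ is not locally injective. If $m=2$, Lemma~\ref{lm:chords} on $[-\rho,\rho]^2$ shows that $y$ is injective: the difference of its values at two distinct points is either a nonzero weighted chord, or a sum of two linearly independent ones.
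\end{proof}

\subsection{Approximation}

Number the rays $\gamma_j$ of a net counterclockwise, with $j$ taken modulo $2m$. On the square $Q_j$ between $\gamma_j$ and $\gamma_{j+1}$, let $(s,t)$ be $(u,v)$ or $(v,u)$, so that $X(s,0)=\gamma_j(s)$ and $X(0,t)=\gamma_{j+1}(t)$. Equation \eqref{eq:chart} is unchanged. In this subsection $\phi\in(0,\pi)$ is the angle from $X_s$ to $X_t$. It may come arbitrarily close to both $0$ and $\pi$, so we must move it away from these values before mollifying.

\begin{lemma}\label{lm:angles}
For an asymptotic net with small $\rho$, there are constants $\vartheta_j\in(0,\pi)$ and bounded measurable functions $\zeta_j$ such that
\begin{equation}\label{eq:angles}
\phi(s,t)=\vartheta_j+\zeta_{j+1}(t)-\zeta_j(s)+O(|s|+|t|)\qquad\text{a.e.\ in }Q_j .
\end{equation}
\end{lemma}

\begin{proof}
The chords $x(s_2,t)-x(s_1,t)$, $s_1<s_2$, are nonzero and depend on a parameter in a convex set. They thus have a continuous real argument $\hat\alpha(s_1,s_2;t)$. Define $\hat\beta(t_1,t_2;s)$ similarly. By Lemma~\ref{lm:chords} and connectedness, we can normalize so that $0<\hat\beta-\hat\alpha<\pi$ whenever $s\in[s_1,s_2]$ and $t\in[t_1,t_2]$.

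Since $x_{st}\in L^\infty$, for a.e.\ $s$ the difference quotients in $s$ converge uniformly in $t$, and symmetrically. Shrinking the chords, we obtain arguments $\alpha(s,t)$ of $x_s$ and $\beta(s,t)$ of $x_t$, which are uniformly Lipschitz in $t$ and in $s$ respectively, with $0\le\beta-\alpha\le\pi$. They are bounded, since they lie within $\pi$ of the continuous functions $\hat\beta(0,\rho;s)$ and $\hat\alpha(0,\rho;t)$. Moreover, $\beta-\alpha=\phi+O(|N-e_3|)$. Set
\[
\vartheta_j=\hat\beta(0,\rho;0)-\hat\alpha(0,\rho;0),\quad\zeta_j(s)=\alpha(s,0)-\hat\alpha(0,\rho;0),\quad\zeta_{j+1}(t)=\beta(0,t)-\hat\beta(0,\rho;0).
\]
The function $\zeta_j$ depends only on the chords of $x\circ\gamma_j$, so the two squares adjacent to $\gamma_j$ define the same function. This proves \eqref{eq:angles}.
\end{proof}

\begin{proposition}\label{pr:approx}
Let $X$ be any net of order $m$ at $p$ that satisfies \eqref{eq:angles}, and define $B$ by \eqref{eq:B}. On a neighborhood of $p$ there are $C^{1,1}$ isometric immersions $f_n$, smooth on $2m$ sectors, that converge in $W^{2,2}$ to an immersion with shape operator $B$. If $m=2$, they can be chosen smooth.
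\end{proposition}

\begin{proof}
We keep $\vartheta_j$ and $\zeta_j$ fixed, decrease $\rho$ as needed, and use a complex isothermal coordinate.

\emph{Opening the angles.} Replace $\gamma_j'$ by $e^{-i\e\zeta_j}\gamma_j'$, and let $X^\e$ solve the resulting Goursat problem on each square. By Lemma~\ref{lm:goursat}, $\|X^\e-X\|_{W^{1,\infty}}\le C\e$. By \eqref{eq:chart}, $\partial_t\arg X_s$ is a smooth function of $(X,X_s,X_t)$ where $X_s\ne0$. Hence on $Q_j$
\[
\arg(X^\e_s/X_s)=-\e\zeta_j(s)+O(\e\rho),\qquad\arg(X^\e_t/X_t)=-\e\zeta_{j+1}(t)+O(\e\rho).
\]
With \eqref{eq:angles}, the new angle is
\[
\phi^\e=(1-\e)\phi+\e\vartheta_j+O(\e\rho).
\]
For small $\rho$ this gives $\sin\phi^\e\ge c(\sin\phi+\e)$. Thus the Jacobian $\Lambda^\e$ is at least $c\e$, and $1/\Lambda^\e\to1/\Lambda$ in $L^1$ by dominated convergence.

\emph{Smoothing.} Next mollify the velocities of the rays of $X^\e$. If $m=2$, mollify instead the velocities of the two whole axes of $[-\rho,\rho]^2$. After halving $\rho$, Lemma~\ref{lm:goursat} and a diagonal argument give maps $X_n:\Sigma_m\to\S$ that are smooth solutions on each square, and on all of $\Sigma_2$ if $m=2$. Their Jacobians are positive in the coordinates $(s,t)$, and
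\begin{equation}\label{eq:convergence}
X_n\to X\ \text{uniformly},\qquad dX_n\to dX\ \text{boundedly a.e.},\qquad1/\Lambda_n\to1/\Lambda\ \text{in }L^1 .
\end{equation}
Let $U$ be a disc about $p$ whose closure lies in the interior of $X(\Sigma_m)$. For large $n$, the map $X_n$ has degree one over $U$, and all its local degrees are positive. So every point of $U$ has exactly one preimage, and $X_n^{-1}$ is continuous and piecewise smooth on $U$.

\emph{The immersions.} Define $B_n$ from $X_n$ by \eqref{eq:B}. It is symmetric, its determinant is $K$, and the Codazzi equation for it is exactly \eqref{eq:wave}. Bonnet's theorem gives an immersion of each square, which we normalize to have the same position and frame at the center. Along a common ray the two frames solve the same equation \eqref{eq:rolling}, so the immersions agree there to first order. They define a $C^{1,1}$ isometric immersion $f_n$ of $U$, which is smooth if $m=2$.

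The tensor $\Lambda_n\,B_n\circ X_n$ is bilinear in the two derivatives of $X_n$, with coefficients that are smooth functions of $X_n$. Changing variables and using \eqref{eq:convergence}, we find that $B_n\to B$ in distributions and that $\int\vp|B_n|^2\,dA\to\int\vp|B|^2\,dA$ for $\vp\in C_c(U)$. Hence $B_n\to B$ in $L^2_\loc(U)$. A subsequence of the frames $R_n$ converges a.e., and then in $W^{1,2}_\loc$ by \eqref{eq:GW}. So $f_n$ converges in $W^{2,2}_\loc(U)$ to an immersion with shape operator $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:approx}]
Two finite-bending immersions with the same shape operator differ by a rigid motion, because \eqref{eq:GW} gives $d(\tilde RR^{-1})=0$. Parts 1 and 2 therefore follow from Lemma~\ref{lm:angles} and Proposition~\ref{pr:approx}.

For part 3, let $C^2$ isometric immersions $f_n$ converge weakly to $f$ near $p$. Their Gauss maps $N_n$ are local diffeomorphisms with Jacobian $K$. Given a point $q$ and a small closed cap about $N(q)$, every subsequence has a further subsequence that converges uniformly on some small circle about $q$, and maps this circle into the cap. The part of the image of the enclosed disc that lies outside the cap is open and closed in the complement of the cap. Its area is small, so it is empty. It follows that $N_n\to N$ locally uniformly.

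Take a closed disc $U$ about $p$ in which $N$ takes the value $N(p)$ only at $p$, and an open cap $\mathcal C$ about $N(p)$ whose closure misses $N(\partial U)$. For large $n$, the map $N_n:U\cap N_n^{-1}(\mathcal C)\to\mathcal C$ is a proper local homeomorphism, hence injective on each component. One component contains a fixed smaller disc about $p$. By the stability of the degree, $|1-m(p)|\le1$, so $p$ is not a branch point.
\end{proof}

\subsection{Optimal regularity}

\begin{proof}[Proof of Theorem~\ref{tm:reg}]
Let $X$ be the net of Proposition~\ref{pr:net}. Take two points $(u_1,v_1)$, $(u_2,v_2)$ of one square, spanning a rectangle $I\times I'$ with sides $a\ge b$; the other case is symmetric. Set
\[
\mathbf a=x(u_2,v_1)-x(u_1,v_1),\qquad\mathbf b=x(u_2,v_2)-x(u_2,v_1),\qquad\delta=|\mathbf a+\mathbf b| .
\]
We claim that $a^3\le C\delta$. By Lemma~\ref{lm:chords},
\begin{equation}\label{eq:area}
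\A(I\times I')\le C|\mathbf a\times\mathbf b|=C|(\mathbf a+\mathbf b)\times\mathbf b|\le C\delta b .
\end{equation}
Since $1/\Lambda\in L^1$, the Cauchy--Schwarz inequality gives $|Q|^2\le C\A(Q)$ for every rectangle $Q$. This proves the claim if $b\ge\kappa a$, where $\kappa>0$ is a small constant fixed below.

If $b<\kappa a$, choose an interval $I''\supset I'$ of length $a$ in the square, and write $\A=\A(I\times I'')$ and $Y(v)=Y(u_2,v)$. Integrate \eqref{eq:freeze} for the rectangle $I\times I''$ over $u$. For a.e.\ $v\in I''$ we get
\[
|\mathbf a\times Y(v)|\ge c\Lambda_I(v)-C\A,\qquad\int_I|T(u,v_1)\times Y(v)|\,du\le C\big(\Lambda_I(v)+\A\big).
\]
For unit vectors, $|Y\times\tilde Y|\le|T\times Y|+|T\times\tilde Y|$. Hence the second estimate implies
\[
|Y(v)\times Y(v')|\le\frac Ca\big(\Lambda_I(v)+\Lambda_I(v')+\A\big).
\]
Integrating over $v'\in I'$ and using \eqref{eq:area}, we get $|\mathbf b\times Y(v)|\le C\kappa(\Lambda_I(v)+\delta+\A)$. Therefore
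\[
c\Lambda_I(v)\le C\delta+C\A+C\kappa\Lambda_I(v).
\]
Integrate over $I''$. If $\kappa$ and $\rho$ are small, this yields $\A\le Ca\delta$. Since $a^4\le C\A$, the claim follows.

The map $x$ is $1$-Lipschitz on $\S$ and $R\circ X$ is Lipschitz. So $R$ is $1/3$-H\"older on the image of each closed square. Any two points near $p$ are connected by at most $2m$ pairs of points, each pair lying in one such image: cut the geodesic between them at its last exit from each image in turn. Thus $f\in C^{1,1/3}$ near $p$.

\emph{Optimality.} Let $\psi(s)=s^2\log^2|s|$, and choose the chart so that $E_1(p)=\partial_1$. Along a curve $\gamma$ through $p$, let $Z$ solve $Z'=\Gamma(\gamma)(\gamma',Z)$ with $Z(0)=E_1$. Let $\gamma$ be the unit-speed curve for which the angle from $\gamma'(u)$ to $Z(u)$ is $\psi(u)$. Let $\tilde\gamma$ be the one for which the angle from its field $Z(v)$ to $\tilde\gamma'(v)$ is $\psi(v)$. Both are found by solving ordinary differential equations.

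The solution $X$ of the Goursat problem on $[-\rho,\rho]^2$ is $C^1$. The signed angle from $X_u$ to $X_v$ satisfies $\phi(u,0)=\psi(u)$ and $\phi(0,v)=\psi(v)$. Apply \eqref{eq:hazz}, which by continuity holds for every rectangle, to the rectangle $Q$ spanned by $0$ and $(u,v)$:
\[
|\phi(u,v)-\psi(u)-\psi(v)|\le C\rho\max_Q|\phi| .
\]
Since $\psi$ increases with $|s|$ near $0$, this gives $\phi\asymp\psi(u)+\psi(v)$. In particular $\Lambda>0$ away from the origin, and $1/\Lambda\in L^1$.

The functions $(X^1,u-v)$ are $C^1$ coordinates near the origin, and $X^2$ is strictly monotone in the second of them. Hence $X$ is injective, and is a net. It satisfies \eqref{eq:angles} with $\vartheta_j=\pi/2$ and with constant $\zeta_j$ alternating between $0$ and $\pi/2$. Proposition~\ref{pr:approx} provides a finite-bending immersion with the shape operator \eqref{eq:B}. It is $C^1$, and it is $C^2$ away from $p$, where $B$ is continuous. So $n=N\circ X$ is $C^1$, with $n_u(0)=-n_v(0)\ne0$.

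The curve $\{X^1=0\}$ is tangent to $(1,-1)$ at the origin. At parameter distance $s$ along it,
\[
|n-n(0)|\asymp s,\qquad|X|\le Cs\,\psi(s)=Cs^3\log^2s .
\]
Thus $N$ is not $\sigma$-H\"older at $p$ for any $\sigma>1/3$.
\end{proof}

\subsection{Constant curvature}

\begin{proof}[Proof of Theorem~\ref{tm:hilbert}]
For $k=1$, equation \eqref{eq:wave} shows that $|X_u|$ depends only on $u$ and $|X_v|$ only on $v$. We reparametrize all asymptotic nets so that both equal $1$.

These coordinates are compatible. Indeed, for $G\in L^2$,
\[
\iint|G\circ X|\,du\,dv\le\|G\|_{L^2}\|1/\Lambda\|_{L^1}^{1/2},
\]
so composition with $X$ maps $W^{1,2}$ to $W^{1,1}$ and obeys the chain rule. The coordinates $\tilde u,\tilde v$ of another net from Proposition~\ref{pr:net} are in $W^{1,2}$, and \eqref{eq:B} gives $\partial_v\tilde u=\partial_u\tilde v=0$. As both nets use arclength, positively oriented charts away from the branch points are related by $(u,v)\mapsto\pm(u,v)+\text{const}$.

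Thus $\g_0=du^2+dv^2$ is a flat metric, with a cone point of angle $m\pi$ at each branch point, and $\g\le2\g_0$. The angle $\phi\in(0,\pi)$ from $X_u$ to $X_v$ is globally defined, and $dA=\sin\phi\,du\,dv$. In a small chart, $\Delta_Q\phi$ is small by the proof of Lemma~\ref{lm:angles} applied to $[-\rho,\rho]^2$. So \eqref{eq:hazz} holds without a multiple of $2\pi$. Hence $\phi_{uv}=\sin\phi$ in distributions, and
\begin{equation}\label{eq:SG}
\Delta_Q\phi=\iint_Q\sin\phi\,du\,dv
\end{equation}
for a.e.\ translate of any immersed coordinate rectangle $Q$ that is free of branch points. In particular, every such rectangle, even an unbounded one, has $\g$-area at most $2\pi$.

\emph{Part 1.} The metric $\g_0$ on $\HH^2$ is complete and its cone angles exceed $2\pi$, so it is CAT(0). Extend each ray from each branch point indefinitely, or until it meets another branch point. These are finitely many $\g_0$-geodesics, and two distinct ones meet at most once. They cut the plane into finitely many regions. Each region is convex and flat, and is bounded by coordinate lines, so it is a product of two intervals. Hence $\HH^2$ has finite area, which is absurd.

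\emph{Part 2.} The flat structure and $\phi$ descend to the closed quotient. Remove its finitely many branch points, and pass to the double cover on which $\partial_u$ and $\partial_v$ are globally defined. Their flows $\mathsf h_s$ and $\mathsf v_t$ are defined a.e., and preserve the finite measure $\nu=du\,dv$.

Fix $\delta>0$, and let $a=\delta/b$. Let $E$ be the set of lower left corners of immersed $a\times b$ rectangles. Up to a null set, a point outside $E$ is carried by $\mathsf h_s$, for some $s\in[0,a]$, to one of finitely many vertical segments of length at most $b$ that end at a puncture. Hence $\nu(E^c)\le C\delta$. For a.e.\ $z\in E$, \eqref{eq:SG} reads
\[
\big[\phi(\mathsf v_b\mathsf h_az)-\phi(\mathsf h_az)\big]-\big[\phi(\mathsf v_bz)-\phi(z)\big]=\int_0^a\!\!\int_0^b\sin\phi(\mathsf v_t\mathsf h_sz)\,dt\,ds .
\]
Integrating over $E$ gives
\[
2\,\|\phi\circ\mathsf v_b-\phi\|_{L^1(\nu)}\ge\delta\Big(\int\sin\phi\,d\nu-C\delta\Big).
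\]
For small $\delta$, the right-hand side is positive and independent of $b$. The left-hand side tends to zero as $b\to0$, a contradiction.
\end{proof}

\section{Discussion}

Together with the known results for $K=0$ and $K>0$, Theorem~\ref{tm:main} gives a local description of the admissible configurations of the plate limit for each sign of the curvature.

\paragraph{Analytical issues}
The Gauss--Codazzi system is hyperbolic, and we considered all of its $L^2$ solutions, with no entropy condition, no bound on the variation, and no time direction. The exponent $2$ enters in two essential places. It makes $d\xi_\pm$ bounded, through the Gauss equation. It also makes the product of two derivatives integrable, which is why the chain rule holds along almost every leaf.

Theorem~\ref{tm:approx} is local. We have not shown that an unbranched immersion can be approximated by smooth ones on a whole large domain, since the perturbation that opens the angles is constructed only on small squares. We have also not treated regularity up to the boundary, or points at which $K$ vanishes, where Lemma~\ref{lm:poincare} degenerates.

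\paragraph{Modeling issues}
The models of ruffled sheets in \cite{GV11,SV21} glue regular patches along asymptotic curves. One might suspect that this ansatz misses other configurations of finite energy, such as those produced by a fine microstructure. Theorems~\ref{tm:main} and~\ref{tm:approx} show that locally it does not. By \eqref{eq:B} and Lemma~\ref{lm:goursat}, a finite-bending configuration is determined near a point, up to a rigid motion, by its $2m$ rays in $\S$ and their signs. It can be approximated there, together with its energy, by piecewise smooth configurations. Of all the singularities that such a sheet can have, only its isolated branch points cannot be removed locally by a small isometric perturbation.

\appendix

\section{Measurability}\label{ap:meas}

Let $w=w^i_\pm$. For $z\in\partial D$, let $\mathcal C(z)$ be the component of $D\cap\{w=w(z)\}$ that contains $z$. If $z_n\to z$, every Hausdorff limit of $\mathcal C(z_n)$ lies in $\mathcal C(z)$. Hence the set $E$ of points $z$ for which $\mathcal C(z)$ meets every path in $D$ from $q$ to $q'$ is closed. For a.e.\ $t$, the number of leaves in $\{w=t\}$ that separate $q$ from $q'$ is $\frac12\#(E\cap\{w=t\})$, which is a measurable function of $t$.

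More generally, a family of $\pm$-leaves is measurable if its endpoints form a Borel set $E\subset\partial D$, up to a null set of levels. Its measure is $\frac12\int_E(|dw^1_\pm|+|dw^2_\pm|)$, the integral being taken along $\partial D$.

\section{On the Goursat problem}\label{ap:goursat}

\begin{proof}[Proof of Lemma~\ref{lm:goursat}]
For small $\rho$, the map
\[
X\mapsto\gamma(u)+\tilde\gamma(v)+\int_0^u\!\!\int_0^v\Gamma(X)(X_u,X_v)
\]
is a contraction, in the norm of $W^{1,\infty}$, of the set $\{X(0)=0,\ |X_u|,|X_v|\le2M\}$. This gives existence, uniqueness, part 2 and the $C^1$ statement.

We have $X_u=P\gamma'(u)$ and $X_v=\tilde P\tilde\gamma'(v)$, where
\[
\partial_vP=\Gamma(X)(P\,\cdot\,,X_v),\qquad P(u,0)=\mathrm{Id},
\]
and $\tilde P$ is defined symmetrically. The matrices $P$ and $\tilde P$ are Lipschitz in both variables, because $X_{uv}\in L^\infty$. If the data are smooth and $X\in C^l$, then $X_{uv}\in C^{l-1}$. So the coefficients of the equation for $P$ have $l$ continuous derivatives in $u$, and then so does $X_u$. By symmetry $X\in C^{l+1}$. This proves part 1.

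For part 3, let $Z=X^\delta-X$ on $(I/2)^2$, and set
\[
\|Z\|=\sup|Z|+\sup_v\int|Z_u|\,du+\sup_u\int|Z_v|\,dv .
\]
Since $\iint|Z_{uv}|\le C\rho\|Z\|$, this norm is bounded by a multiple of the $W^{1,1}$ distance between the data, and tends to zero. Hence $P^\delta\to P$ and $\tilde P^\delta\to\tilde P$ uniformly. Let $\eta_\delta\ge0$ be the mollifier, which we take to be supported in $[0,\delta]$. By bilinearity and the continuity of $P$ and $\tilde P$,
\[
(X^\delta_u\times X^\delta_v)(u,v)=\iint\eta_\delta(s)\,\eta_\delta(t)\,(X_u\times X_v)(u+s,v+t)\,ds\,dt+o(1)
\]
uniformly. The right-hand side is at least $\e/2$ for small $\delta$.
\end{proof}

\end{document}
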